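\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Finite measure of the singular set]{Finite Hausdorff measure of the singular set in optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the optimal map between continuous positive densities, with an arbitrary bounded smooth target in $\R^n$, is regular outside a closed set of locally finite $(n-1)$-dimensional Hausdorff measure. No convexity or curvature condition is imposed on either domain. When the source is convex, the total measure of the singular set is finite.
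\end{abstract}

\maketitle

\section{Introduction}

Let $f,g$ be probability densities concentrated on bounded open sets $\Omega,\Omega^*\subset\R^n$, $n\ge2$, where they lie between $1/\lambda$ and $\lambda$. Brenier's theorem \cite{Br} provides a Lipschitz convex function $u$ with $(Du)_\sharp f=g$. The dual potential and the singular set are
\[
v(y)=\sup_{x\in\Omega}\{x\cdot y-u(x)\},\qquad \Sigma=\{x\in\Omega:\partial u(x)\cap\Omega^*=\emptyset\}.
\]
Caffarelli \cite{C92} showed that $u$ is regular if $\Omega^*$ is convex, and that otherwise $Du$ may jump across a hypersurface. By Figalli \cite{F} and Figalli--Kim \cite{FK}, $\Sigma$ is a relatively closed Lebesgue null set. Outside it $u$ is strictly convex and locally $C^{1,\beta}$, and smooth if the densities are smooth. General costs are treated in \cite{DF15}.

De Philippis and Figalli \cite{DF14} asked how small $\Sigma$ really is. For two separated convex targets it is a hypersurface \cite{KM}, whose $C^{2,\alpha}$ regularity was proved by Chen and Liu \cite{CL}. Polygonal and polyhedral targets are studied in \cite{CLL,CP,McR}. For smooth domains and densities, Chen, Li, Li, Liu and Wu \cite{CD} recently proved that $\dim_{\HH}\Sigma\le n-1$. Their theorem concerns the singular points at which $u$ is differentiable, and it does not bound the measure of either this set or the jump set. Finiteness of the measure, which holds for the cut locus of a smooth hypersurface \cite{LN}, was conjectured in the plane by Mooney and Rakshit \cite[Section 5]{MR}. We prove it in every dimension.

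\begin{theorem}\label{main}
Assume that $\partial\Omega^*$ is $C^\infty$, $f\in C(\Omega)$ and $g\in C(\overline{\Omega^*})$. Then
\[
\HH^{n-1}(\Sigma\cap K)<\infty\qquad\text{for every compact }K\subset\Omega.
\]
If moreover $\Omega$ is convex and $f\in C(\overline\Omega)$, then $\HH^{n-1}(\Sigma)<\infty$.
\end{theorem}

The target may have saddle points and points of infinite type. Since $u\in W^{2,1}_{\rm loc}(\Omega\setminus\Sigma)$ by \cite{C90}, the theorem implies that $D^2u$ has no Cantor part \cite{AFP}. We do not prove that all of $\Sigma$ is rectifiable.

The set $\Sigma$ is covered by the gradient images of sections of $v$ centred on $\partial\Omega^*$, and each section has a covering cost. A section is \emph{flat} if, after normalisation, $\partial\Omega^*$ is close to a hyperplane in it. We show that flatness persists at all smaller heights, and that the singular set coming from a flat section has measure bounded by its cost. It remains to sum the costs of the first flat sections. This is possible for sections that are long in a direction tangent to $\partial\Omega^*$, because $v$ is semiconvex on $\partial\Omega^*$. The main step, Proposition \ref{key}, is that the other non-flat sections have finite total cost over all heights. There are three cases.

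\begin{itemize}
\item[]\textbf{Case I:} the section has two long axes.
\item[]\textbf{Case II:} it has one long axis, of almost unit length.
\item[]\textbf{Case III:} it is a small needle that meets a thin part of $\Omega^*$ or of its complement.
\end{itemize}

In Cases I and II we gain a power of the height by counting sections along algebraic sets. Case III is critical, and there we follow each run of such needles down from its first height. The cost decays geometrically along a run. Apart from a summable family, a long run can only start next to a new flat section, and this lets us sum over the runs.

We borrow from \cite{CD} the covering cost, the use of Macbeath regions, the replacement of the boundary by Taylor polynomials, and the special role of limits depending on one variable. The persistence of flatness rests on the monotonicity formula of Collins and Tong \cite{CT}. The geometric decay of sections goes back to Caffarelli \cite{C96}.

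Section \ref{S2} fixes notation and proves the counting lemmas. Section \ref{S3} gives two H\"older estimates. Flat and non-flat sections are studied in Sections \ref{S4} and \ref{S5}, and Theorem \ref{main} is proved in Section \ref{S6}.

\section{Preliminaries}\label{S2}

Fix $K$ as in Theorem \ref{main}, with $K=\overline\Omega$ for the last assertion. Put
\[
Z=\partial\Omega^*,\qquad Z_K=\{y\in Z:\partial v(y)\cap K\neq\emptyset\},\qquad d=n-2 .
\]
Write $\Omega^*=\{P>0\}$, where $P$ has bounded derivatives of all orders and $|DP|=1$ on $Z$. The Legendre transform $v^*$ equals $u$ in $\Omega$, and
\begin{equation}\label{mass}
\int_{\partial v(A)}f=\int_Ag\qquad\text{for Borel sets }A.
\end{equation}
For $x\in\Omega$ the extreme points of $\partial u(x)$ lie in $\overline{\Omega^*}$. Hence $\Sigma\cap K\subset\partial v(Z_K)$. We write $\approx$ for comparability, of numbers or of symmetric convex bodies, and $E^\circ$ for the polar of $E$.

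\subsection{Sections}
Let $\Delta(x,y)=v(y)+v^*(x)-x\cdot y\ge0$ and $v_h(y)=h\log\int e^{(x\cdot y-v^*(x))/h}dx$.

\begin{definition}
For $y\in\R^n$ and $h>0$, set
\begin{align*}
M_h(y)&=\{e:v(y+e)+v(y-e)-2v(y)\le h\},\\
E_h(y)&=\{e:D^2v_h(y)e\cdot e\le h\},\qquad G_h(y)=\{x:\Delta(x,y)\le h\}.
\end{align*}
We call the pair $(y,h)$ a section. When it is understood we write $M,E,G$, denote by $\bar x$ the centre of mass of $G$, and put $S_t=\{\Delta(\bar x,\cdot)\le th\}$.
\end{definition}

If $x\in\partial v(y)$, then $0\le\Delta(x,\cdot)\le h$ on $y+M$. By convexity, for $0<t\le1$ and $y'\in y+\frac18M$,
\begin{equation}\label{nest}
tM_h\subset M_{th}\subset M_h,\quad \tfrac14M_h(y)\subset M_h(y')\subset4M_h(y),\quad \partial v(y')\subset x+2hM^\circ .
\end{equation}
The support function of $G$ is $\inf_{t>0}(v(y+te)-v(y)+h)/t$. So for $e\in\partial M$ the oscillation of $x\cdot e$ on $G$ lies between $h$ and $3h$. For $t\ge1$, $G_{th}$ lies in the $t$-fold dilate of $G_h$ about any $x\in\partial v(y)$. Thus the probability measure proportional to $e^{-\Delta(\cdot,y)/h}$ has, in each direction, standard deviation comparable to the width of $G$. Its mean is $Dv_h(y)$ and its covariance is $hD^2v_h(y)$. Therefore, with dimensional constants,
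\begin{equation}\label{equiv}
E\approx M,\qquad G-G\approx hE^\circ,\qquad Dv_h(y)\in x+ChE^\circ .
\end{equation}

Fix a small dimensional constant $\rho$ with $2\sqrt\rho\,E\subset\frac18M$, and call $Q=y+\rho E$ the \emph{core}. Let $a_1\ge\dots\ge a_n$ be the semiaxes of $E$, and let $\xi$ be a unit vector along the longest. Define
\[
\vt=\frac{h^n}{|E|^2},\qquad \mm=h^{d/2}a_1,\qquad \cc=\frac{h^{n-1}a_1}{|E|}=\sqrt\vt\,\mm,\qquad \cc_\pi=h^{n-\frac{j+1}2}\frac{|\pi E|}{|E|},
\]
where $\pi$ is an orthogonal projection of rank $j$. We call $\cc$ the \emph{cost}.

The \emph{frame} of $(y,h)$ consists of affine coordinates in which $y=0$ and $E=B_1$, with $v$ replaced by $\Delta(x,\cdot)/h$ for some $x\in\partial v(y)$. The sets above transform covariantly. The numbers $a_i,\vt,\mm,\cc,\cc_\pi$ always refer to the original coordinates.

\begin{lemma}\label{basic}
Let $t,\Lambda\ge1$ and $0<\theta<1$.
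\begin{enumerate}
\item[(i)] $y+M\subset S_3$ and $S_t\subset y+CtE$. If $y'\in S_t$, then $G\subset G_{Cth}(y')$.
\item[(ii)] $\bar x+(1-\theta)(G-\bar x)\subset\partial v(S_{1/\theta})$.
\item[(iii)] If $\partial v(S_4)\subset\bar x+\Lambda hE^\circ$, then $(1+c/\Lambda)M_h\subset M_{2h}$.
\item[(iv)] If $|\partial v(S_8)|\le\Lambda|G|$, then $\partial v(S_4)\subset\bar x+C\Lambda hE^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the frame, so that $0\le v^*\le1$ on $G$, and let $w=\Delta(\bar x,\cdot)$.

(i) We have $w(e)+w(-e)\le3$ for $e\in M$. For $y'\in S_t$, the affine function $\Delta(\cdot,y')-v^*$ is at least $-1$ on $G$ and at most $t$ at $\bar x$. It is therefore bounded by $Ct$ on $G$, which gives the other two claims.

(ii) Let $x$ be in the dilated set and $y'\in\partial v^*(x)$. Convexity on the ray from $\bar x$ through $x$ gives $y'\cdot(x-\bar x)\le(1-\theta)/\theta$. Hence $w(y')\le1/\theta$.

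(iii) The function $w$ is $\Lambda$-Lipschitz on $S_4$, and $M\subset S_3\cap B_C$.

(iv) Let $y'\in S_4$. The convex set of all $p$ with $p\cdot(y''-y')\le8-w(y')$ on $S_8$ lies in $\partial w(S_8)$. It contains $B_c$ and $\partial w(y')$, so its volume bounds every element of $\partial w(y')$.
\end{proof}

By \eqref{mass}, \eqref{nest} and (ii),
\begin{equation}\label{dens}
c\,\frac{|\Omega^*\cap Q|}{|E|}\le\vt\le C\,\frac{|\Omega^*\cap S_2|}{|E|}\le C .
\end{equation}
Call a section \emph{$\Lambda$-doubling} if $|\Omega^*\cap S_8|\le\Lambda\vt|E|$. This holds whenever $\vt\ge C/\Lambda$. If $(y,h')$ is $\Lambda$-doubling for all $h'\in[h,H]$, then (iii) and (iv) give
\begin{equation}\label{decay}
E_h(y)\subset C(h/H)^{c(\Lambda)}E_H(y).
\end{equation}
The upper bound in \eqref{dens}, and \eqref{decay}, require the subgradients involved to lie in $\Omega$ up to a null set. We arrange this after Lemma \ref{holder}.

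\subsection{Counting}
Points $y_i$ are \emph{$h$-separated} if the sets $y_i+\rho^2E_h(y_i)$ are disjoint. A maximal such family in a set $A$ is a \emph{net}, and its cores cover $A$. For a function $\Phi$ of the section, put
\[
[\Phi]_h(A)=\sup\Big\{\sum_i\Phi(y_i,h):\ y_i\in A\ \text{ are $h$-separated}\Big\}.
\]
We use two consequences of \eqref{nest} and volume comparison without further mention. First, if each point of an $h$-separated family is moved by a vector in its own $\sqrt\rho\,E$, then at any height $h'\le h$ the new points split into boundedly many separated families. Second, $[\Phi]_{\eta h}(Q)\le C_\eta\Phi(y,h)$ for $\Phi=1,\mm,\cc,\cc_\pi$. To pass from height $h$ to $\eta h$ we always sum over the cores of a net.

All semialgebraic sets below have bounded complexity, and we use their standard properties \cite{BCR}. The Yomdin--Gromov lemma \cite{Bu} states that such a set of dimension $m$ in a fixed ball is the union of boundedly many images of maps $\varphi:(0,1)^{m'}\to\R^n$, $m'\le m$, with bounded $C^2$ norm. For such a map and bounded vectors $x,x'$, put $p=D\varphi(z)^Tx+Cz$ and $p'=D\varphi(z')^Tx'+Cz'$, as in Minty's parametrisation. For $C$ large, Taylor's formula gives
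\begin{equation}\label{minty}
(p-p')\cdot(z-z')\ge(x-x')\cdot(\varphi(z)-\varphi(z'))+|z-z'|^2 .
\end{equation}

\begin{lemma}\label{count}
Work in a bounded region in the original coordinates, or in the ball $B_{\sqrt\rho}$ of a frame. Let $\pi$ be an orthogonal projection of rank $j$ with kernel $F$, and let $Y\subset\R^j$ be semialgebraic of dimension at most $m$. If $y_i\in\pi^{-1}Y$ are $h$-separated and $h\le1$, then
\[
\sum_i\frac{h^{n-j}}{|E_h(y_i)\cap F|}\le Ch^{-m/2}.
\]
In particular, for $j=n$ there are at most $Ch^{-m/2}$ points.
\end{lemma}

\begin{proof}
By \eqref{nest} and \eqref{equiv}, $Dv_h$ is bounded in the region considered. The $i$-th term is comparable to the volume of the image of $y_i+\rho^3E_h(y_i)\cap F$ under the $F$-component of $Dv_h$. It suffices to show that at most $Ch^{-m/2}$ of these images contain a given point.

Let $\tilde y_i$ be the corresponding preimages and $x_i=\pi Dv_h(\tilde y_i)$. Integrating $D^2v_h$ along the segment from $\tilde y_i$ to $\tilde y_l$ gives $(x_i-x_l)\cdot(\pi y_i-\pi y_l)\ge ch$ for $i\ne l$. In each chart of $Y$, \eqref{minty} then gives $|p_i-p_l|\ge c\sqrt h$. The $p_i$ lie in a bounded subset of $\R^{m'}$.
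\end{proof}

\begin{lemma}\label{thin}
For $\eta\in(0,1)$ there is $\eps(\eta)>0$ with the following property. In the frame of $(y,h)$, let $A\subset Q$ lie within distance $\eps(\eta)$ of a semialgebraic set $A'$.
\begin{enumerate}
\item[(i)] If the projection of $A'$ along $\ker\pi$ has measure at most $\eps(\eta)$ in the frame, then $[\cc_\pi]_{\eta h}(A)\le C_0\,\cc_\pi(y,h)$.
\item[(ii)] If both projections of $A'$ in an orthogonal splitting $\R\times\R^{n-1}$ have measure at most $\eps(\eta)$, then $[1]_{\eta h}(A)\le C_0\eta^{-d/2}$.
\end{enumerate}
Here $C_0\ge2$ depends only on $n$ and the complexity of $A'$.
\end{lemma}

\begin{proof}
Each point of a set of measure $\eps$ in $\R^j$ is within $C\eps^{1/j}$ of its boundary. The ellipsoids of height $\eta$ contain $B_{c\eta}$. So in (i) we may move the points until their projections lie on the boundary of the projection of $A'$, and apply Lemma \ref{count} with $m=j-1$. The terms of that sum, multiplied by $\eta^{(j-1)/2}$, are comparable to $\cc_\pi(y_i,\eta h)/\cc_\pi(y,h)$. In (ii) we move the points onto the product of the two boundaries, which has dimension at most $d$.
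\end{proof}

\section{H\"older estimates}\label{S3}

Sections need not be doubling. In both lemmas of this section we restore enough doubling by passing to a section that maximises a suitable quantity.

\begin{lemma}\label{holder}
There is $\alpha\in(0,\frac12)$ such that $\operatorname{diam}G_h(y)\le C_Rh^\alpha$ whenever $h\le1$, $|y|\le R$ and $G_h(y)$ meets $K$. Equivalently, $a_n\ge ch^{1-\alpha}$.
\end{lemma}

\begin{proof}
Let $x_0\in K\cap G_{h_1}(y_1)$ with $|y_1|\le R$. Since $u$ is Lipschitz, $|G_{2h_1}(y_1)|\ge ch_1^n$. Let $w$ denote the mean width of $G$ and let $p\ge n+1$ be large. Among sections with $2h_1\le h\le2$ and $x_0\in G$, choose one that maximises
\[
\Phi=|G|\,w^p\,h^{-n-1}
\]
up to a factor $2$. It suffices to bound $\Phi$, for then the lemma holds with $\alpha=1/p$. If $\Phi$ is large, then $h$ and $h/w$ are small. We show that this is impossible.

Let $y'\in S_t$ with $Cth\le2$. The set $G'=G_{Cth}(y')$ contains $G$ and $\partial v(y')$. By maximality, $|G'|\le Ct^{n+1}|G|$, and the mean width of $G'$ is at most $(Ct^{n+1})^{1/p}w$. Consequently
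\begin{equation}\label{engulf}
\partial v(S_t)\subset\bar x+C_thE^\circ,\qquad \partial v(S_t)\subset G+B_{\eps w},
\end{equation}
where $C_t$ is independent of $p$, and $\eps\to0$ as $p\to\infty$ with $t$ fixed.

Contract $G$ by $\frac12$ about $\bar x$, and then by a small fixed factor about $x_0$. The result lies in $\Omega$. By Lemma \ref{basic}(ii) and \eqref{mass}, $|\Omega^*\cap S_{t_0}|\ge c|G|$ for a fixed $t_0$. By \eqref{engulf}, $S_{t_0}+cE\subset S_{2t_0}$.

We can cover $\Omega^*$ by finitely many subsets $U$, each with an open cone $\Gamma$ such that $U+(\Gamma\cap B_r)\subset\Omega^*$. Choose $U$ with $|U\cap S_{t_0}|\ge c|G|$, and a unit vector $e\in\Gamma$ along which $G$ has width at least $cw$. Lines parallel to $e$ meet $S_{t_0}$ in length at most $Ch/w$. So for large $m$, and $h/w$ small enough,
\[
V=(U\cap S_{t_0})+[0,mh/w]\,e\subset\Omega^*,\qquad |V|\ge cm|G|.
\]

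Take $t=C'm$ with $C'$ large, and $p$ so large that $\eps\le1/m$ in \eqref{engulf}. Let $x_e$ maximise $x\cdot e$ on $G$, and let $y'\in S_{2t_0}$. While $y'+se\in S_t$, the function $\Delta(\bar x,y'+se)$ grows at rate at most $Cw$, and $\Delta(x_e,y'+se)$ at rate at most $\eps w$. The first bound keeps $y'+se$ in $S_t$ for $0\le s\le mh/w$. The second, with Lemma \ref{basic}(i), gives $0\le\Delta(x_e,\cdot)\le Ch$ on $V+cE$, with $C$ independent of $m$. Thus $\partial v(V)\subset x_e+ChE^\circ$, and $|V|\le C|G|$ by \eqref{mass}. This is a contradiction for large $m$.
\end{proof}

When $K\subset\Omega$, we apply the lemma to a compact neighbourhood $K'\subset\Omega$ of $K$; in the convex case let $K'=\overline\Omega$. From now on the sections of $v$ that we estimate are centred in bounded dilates of sections at points of $Z_K$, of height at most $\bar h$. By Lemmas \ref{basic}(i) and \ref{holder}, for small $\bar h$ their subgradients lie in $K'$. So \eqref{dens}, \eqref{decay} and Lemma \ref{holder} apply to them. In particular $\cc\le C\mm$.

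\begin{lemma}\label{growth}
There is $\gamma\in(0,1)$ such that, if $y\in Z_K$, $h\le H\le\bar h$ and $a_2(y,h)\le h^{1/2-\alpha/10}$, then
\begin{equation}\label{G}
\vt(y,h)\,a_1(y,h)^{3/2}\le C(h/H)^\gamma a_1(y,H)^{3/2}.
\end{equation}
Moreover, at height $h$ the projection of $\Omega^*\cap(y+\rho^2E)$ on $\R\xi$ has measure at most $C\vt a_1$.
\end{lemma}

\begin{proof}
It suffices to treat $H\le h^{1-\alpha/10}$; the general case follows with $\gamma\alpha/10$ in place of $\gamma$. Keep $\xi=\xi(y,h)$ fixed, and for any section let $a$ be the half-width of $E$ along $\xi$. By \eqref{equiv}, a section of height $h'$ satisfies
\begin{equation}\label{Xi}
\Xi:=\vt a^{3/2}\approx (h')^{3/2-n}|G|^{1/2}|\pi_{\xi^\perp}G|^{3/2}.
\end{equation}
Let $x_*$ be the centre of mass of $G_H(y)$, and put $\zeta=2-\Delta(x_*,\cdot)/H$, so that $\zeta(y)\ge1$. Consider the sections $(y',h')$ with $\zeta(y')>0$ and $h\le h'\le H$. By Lemmas \ref{basic}(i) and \ref{holder},
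\[
B_r\subset E_{h'}(y')\subset CE_H(y)\subset Ch^{-\alpha/10}E_h(y),\qquad r=ch^{1-\alpha}.
\]

\emph{Step 1.} For such a section, the slab $V=\rho^2E\cap\{|e\cdot\xi|\le r\}$ contains $B_{cr}$, and $(\operatorname{diam}V)^2\le Ch^{1-2\alpha/5}\ll r$. By the interior ball condition, $|\Omega^*\cap(q+V)|\ge c|V|\approx r|E|/a$ for every $q\in\Omega^*$. Summing over disjoint slabs and using \eqref{dens}, we get
\begin{equation}\label{slab}
\vt a\ge c\,\big|\xi\cdot\big(\Omega^*\cap(y'+\tfrac\rho2E)\big)\big|.
\end{equation}
This proves the last assertion.

\emph{Step 2.} Let $\Phi=\Xi\,\zeta(y')^p(h')^{-\gamma}$. Suppose that a section satisfies $\Phi\ge\sup\Phi/\Lambda$ and $h'\le\zeta(y')H/p$, where $p\ge p(\Lambda)$. We claim that
\begin{equation}\label{eng2}
\zeta^p\ge c(\Lambda)\zeta(y')^p\ \text{ on }S_4,\qquad \partial v(S_4)\subset\bar x+C(\Lambda)h'E^\circ .
\end{equation}
Indeed, $\Xi$ is comparable at all points of the core, so $\zeta\le(C\Lambda)^{1/p}\zeta(y')$ there. Since $\zeta+\Delta(\bar x,\cdot)/H$ is affine, it follows that $|\zeta/\zeta(y')-1|\le C(\Lambda)/p$ on $S_4$. For $y''\in S_4$, the set $G_{Ch'}(y'')$ contains $G$. By \eqref{Xi} its volume is then at most $C(\Lambda)|G|$. This proves \eqref{eng2}.

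\emph{Step 3.} Choose $(y',h')$ with $\Phi\ge\frac12\sup\Phi$, and let $m$ be large. If $mh'\ge\zeta(y')H/(2p)$, then $\Phi\le CH^{-\gamma}a_1(y,H)^{3/2}$ and \eqref{G} follows. Assume the contrary, and use primes for the quantities of this section.

By \eqref{eng2} and Lemma \ref{basic}(i), the ellipsoids of height $h'$ at points of $S_2$ are comparable. By \eqref{dens}, there is $y''\in S_2$ such that $\Omega^*\cap(y''+\rho^2E_{h'}(y''))$ has volume at least $c\vt'|E'|$. Its projection on $\R\xi$ has measure at least $c\vt'a'$. So \eqref{slab} gives
\[
\Xi(y'',h'')\ge c\,\Xi'\,\big(a(y'',h'')/a'\big)^{1/2}\qquad\text{for }h'\le h''\le mh'.
\]
Choose $\gamma$ with $m^\gamma\le2$. Then Step 2 applies to all these sections, with $\Lambda$ independent of $m$ and $p$. Lemma \ref{basic}(iii) gives $a(y'',mh')\ge cm^ca'$. For large $m$ this makes $\Phi(y'',mh')>\sup\Phi$, which is absurd.
\end{proof}

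\section{Flat sections}\label{S4}

\begin{definition}\label{defflat}
A section $(y,h)$ with $y\in Z$ is flat if, on the ball $B_{1/\eps_*}$ of its frame,
\[
|D^2P|\le\eps_*|DP(0)|\qquad\text{and}\qquad \det D^2v=\theta\chi_{\{P>0\}}
\]
in the Alexandrov sense, for a function $\theta$ with $\sup\theta\le(1+\eps_*)\inf\theta$.
\end{definition}

The small constant $\eps_*$ is fixed in Lemma \ref{flat}. The limiting problem is handled by the monotonicity formula of \cite{CT}, whose short proof in this case we include.

\begin{lemma}\label{model}
Let $w$ be convex on $\R^n$ with $\det D^2w=\chi_{\{y_n>0\}}$. Then $w$ is strictly convex in $\{y_n\ge0\}$, and its sets $M_t=M_t(0)$ satisfy
\[
c\,t^{0.51}M_1\subset M_t\subset Ct^{0.49}M_1\qquad(0<t\le1),
\]
with dimensional constants.
\end{lemma}

\begin{proof}
Lemma \ref{basic} applies to $w$. It gives $\vt\approx1$ and \eqref{decay} at all points of $\{y_n\ge0\}$ and all heights. Hence $w$ is strictly convex there, and smooth in $\{y_n>0\}$ by \cite{C90}. Also by \eqref{decay}, the solutions normalised by $w\ge w(0)=0$ and $M_1\approx B_1$ form a compact family. By compactness, the sets $\{w<t,\ y_n>0\}$ are uniformly bounded in this family for each $t$.

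Assume $w\ge w(0)=0$, and put $x=Dw(y)$, $\psi=x\cdot y$ and
\[
\Psi(t)=t^{-\frac n2-1}\int_{\{y_n>0\}}(t-\psi)_+\,dy .
\]
This quantity is invariant under normalisation, so it is bounded. The map $Dw$ preserves volume, and its image has full measure in the convex domain of $w^*$. The function $\psi$ is nondecreasing along rays from the origin, both in $y$ and in $x$. Integrating by parts along these two families of rays gives
\begin{align*}
2n\int(t-\psi)_+&\ge\int_{\{\psi<t\}}\big(y\cdot D_y\psi+x\cdot D_x\psi\big)\\
&=\int_{\{\psi<t\}}\Big(4\psi+\big|(D^2w)^{\frac12}y-(D^2w)^{-\frac12}x\big|^2\Big).
\end{align*}
Thus $\Psi$ is nonincreasing. If it is constant, then $D^2w\,y=Dw$ in the half-space. In that case $w^*$, and hence $w$, is homogeneous of degree two.

Let $t_0=2^{-100}$. By compactness there is $\Lambda$ such that $\Psi(t/\Lambda)-\Psi(\Lambda t)\le1/\Lambda$ implies $\frac12\sqrt{t_0}M_t\subset M_{t_0t}\subset2\sqrt{t_0}M_t$. The hypothesis fails for only boundedly many $t=t_0^j$, and the lemma follows.
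\end{proof}

\begin{lemma}\label{flat}
There are $\eps_*,\eta_*>0$ such that every flat section $(y,h)$ has the following properties.
\begin{enumerate}
\item[(i)] If $y'\in Z\cap Q$ and $t\le\eta_*$, then $(y',th)$ is flat and $t^{0.52}E\subset E_{th}(y')\subset t^{0.48}E$.
\item[(ii)] If $y',y''\in\overline{\Omega^*}\cap(y+E)$, $y''-y'\notin\rho^5E$ and $x\in\partial v(y')$, then $\Delta(x,y'')\ge ch$.
\item[(iii)] $\HH^{n-1}(\Omega\cap\partial v(Z\cap Q))\le C\cc(y,h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the frame and let $\eps_*\to0$. Lemma \ref{basic} gives $\theta\approx1$. Applied at increasing heights, it bounds $v$ on each fixed ball. Up to a rotation and a constant factor, every limit is as in Lemma \ref{model}. This proves (ii), and the inclusions in (i) for $\eta_*^2\le t\le\eta_*$. In passing to the frame of $(y',th)$, $|D^2P|$ is multiplied by at most $t^{0.96}$ and $|DP(0)|$ by at least $\frac12t^{0.52}$. So the new section is flat, and (i) follows by iteration.

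For (iii), let $x\in\Omega\cap\partial v(y')$ with $y'\in Z\cap Q$. We claim that $\partial v^*(x)$ is not contained in a small fixed ball about $y'$. Suppose it is. By (i) and (ii), for $y''$ near $y'$,
\begin{equation}\label{twoside}
\Delta(x,y'')\le C|y''-y'|^{25/13},\qquad \Delta(x,y'')\ge c|y''-y'|^{25/12}\ \text{ if }y''\in\overline{\Omega^*}.
\end{equation}
Since the extreme points of $\partial v^*(x)$ lie in $\overline{\Omega^*}$, we get $\partial v^*(x)=\{y'\}$. Normalise so that $x=y'=0$, $v^*(0)=0$, and $e_n$ is the inner normal. For almost every small $x'$, the point $Dv^*(x')\in\overline{\Omega^*}$ is small, and \eqref{twoside} gives $|Dv^*(x')|\le C|x'|^{12/13}$. As $Z$ is $C^2$, we have $\partial_nv^*(x')\ge-C|x'|^{24/13}$. Hence $v^*(-te_n)\le Ct^{37/13}$. But the first bound in \eqref{twoside} gives $v^*(-te_n)\ge ct^{25/12}$. This contradiction proves the claim.

So the set in (iii) consists of points of $B_C$ at which the $1$-Lipschitz convex function $\sup_{|y''|\le1}(x\cdot y''-v(y''))$ has a subdifferential of diameter at least $c$. Up to an $\HH^{n-1}$-null set, these are jumps of size at least $c$ of its gradient. They form a rectifiable set of measure at most $C$, by the $BV$ bound \cite{AFP}. Returning to the original coordinates multiplies this measure by at most $\prod_{i\ge2}h/a_i\approx\cc$.
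\end{proof}

Let $h_l=\eta^lh_0$ for $l\ge0$, where $\eta$ and $h_0$ are chosen in Section \ref{S5}. We call $l$ the \emph{level} and write $[\,\cdot\,]_l$ for $[\,\cdot\,]_{h_l}$. Cover $Z$ by finitely many graphs over cubes, and let $r_0$ be much smaller than a Lebesgue number of this cover. Let $\mathcal W_l^N$ be the set of $y\in Z$ such that
\begin{itemize}
\item $y$ is flat at level $l$, but not at any level $i\le l-N$;
\item at level $l$, $a_1\le r_0$ and $E\cap T_yZ$ contains a vector of length $a_1/N$.
\end{itemize}

\begin{lemma}\label{pack}
For every $N$, $\sum_l[\mm]_l(\mathcal W_l^N)<\infty$.
\end{lemma}

\begin{proof}
Take a separated family at each level, and restrict the levels to one residue class modulo a large integer. Denote the resulting sections by $(y_i,H_i)$, with ellipsoids $E_i$. If $i\ne j$ and $H_j\le H_i$, then $y_j\notin y_i+\rho^2E_i$. For equal heights this is separation, and otherwise Lemma \ref{flat}(i) would make $y_j$ flat too early. By \eqref{nest}, $y_j+\rho^4E_j$ then misses $y_i+2\rho^4E_i$.

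On $Z\cap(y_i+\rho^4E_i)$, some graph coordinate ranges over an interval of length $c(N)a_1$. We may assume that the chart and the coordinate are the same for all $i$. Fix a value of that coordinate, and let $\varphi$ parametrise the corresponding $d$-dimensional slice. Consider those $i$ for which there is a point $\varphi(z_i)\in y_i+\rho^4E_i$, and define $p_i$ as in \eqref{minty} from a subgradient of $v$ there.

Let $H_j\le H_i$, and let $z'$ be a point of $[z_i,z_j]$ with $\varphi(z')$ on the boundary of $y_i+2\rho^4E_i$. By \eqref{minty} and Lemma \ref{flat}(ii),
\[
|p_j-p_i|\ge(p'-p_i)\cdot\frac{z'-z_i}{|z'-z_i|}\ge\frac{cH_i}{|z'-z_i|}+|z'-z_i|\ge c\sqrt{H_i}.
\]
So balls of radii $c\sqrt{H_i}$ about the $p_i$ are disjoint, and $\sum H_i^{d/2}\le C$ on each slice. Integrating over the slices proves the lemma.
\end{proof}

\section{Non-flat sections}\label{S5}

Fix $\tau=\min\{\alpha/10,\gamma^2/400\}$. A section at a point of $Z_K$ is \emph{wide} if $a_2>h^{1/2-\tau}$. It is \emph{long} if it is not wide and $a_1>h^{10\tau}$. It is a \emph{needle} if it is neither wide, long nor flat. For a needle put
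\[
\kappa=\frac{\max\{DP(y)\cdot e:\ e\in E,\ e\perp\xi\}}{\max_{y+E}|P|}.
\]
The needle is \emph{regular} if $\kappa\ge\kappa_0$ and \emph{irregular} otherwise. Let $\mathcal N_l$ be the set of points of $Z_K$ that are not flat at any level $i\le l$. Let $\mathcal R_l\subset\mathcal N_l$ consist of those that are regular needles at some level in $[l-J,l]$.

\begin{proposition}\label{key}
The constants $\eta,\kappa_0,J,h_0$ can be chosen, in this order, so that
\[
\sup_l\,[\cc]_l(\mathcal R_l)<\infty\qquad\text{and}\qquad\sum_l\,[\cc]_l(\mathcal N_l\setminus\mathcal R_l)<\infty .
\]
\end{proposition}

In Cases I and II we prove that, with $\delta=\gamma\tau/8$ and for all $h\le\bar h$,
\begin{equation}\label{bad}
[\cc]_h\big(\{y\in Z_K:(y,h)\text{ is wide or long}\}\big)\le Ch^\delta .
\end{equation}
In these two cases $\eta$ is an auxiliary ratio, unrelated to the levels.

\subsection{Case I: wide sections}
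Fix a small $\eps>0$, and let $h$ be small. Divide $Z$ into $Ch^{-n\eps}$ patches of diameter $h^\eps$. Each is within $C^1$ distance $h^2$ of a polynomial graph $Z'$, whose degree depends only on $\eps$. Let $A\subset Z_K$ lie in one patch, and let $\pi$ be a coordinate projection of rank $j\in\{1,2\}$. We claim that for $h\le H\le\bar h$,
\begin{equation}\label{rec}
[\cc_\pi]_{\eta H}(A)\le C_0[\cc_\pi]_H(A)+C_\eta\sup_A\vt(\cdot,H)^{1/2}.
\end{equation}
Take a net of $A$ at height $H$, and put $Z_i'=Z'\cap(y_i+2\rho E_i)$. If $|\pi Z'_i|\le c\,\eps(\eta)|\pi E_i|$, Lemma \ref{thin}(i) applies and gives the first term. Almost every fibre of $\pi$ on $Z'$ has dimension at most $n-1-j$. Applying Lemma \ref{count} to the fibres and integrating, we get $\sum_i|\pi Z_i'|\le CH^{-(n-1-j)/2}$. Since $\cc_\pi=\sqrt\vt\,H^{(n-1-j)/2}|\pi E|$, the remaining net points give the second term.

Choose $\eta$ with $2C_0\le\eta^{-\eps}$. Iterating \eqref{rec} and summing over the patches gives $[\cc_\pi]_h(Z_K)\le Ch^{-(n+1)\eps}$. A wide section has $\cc_\pi\ge c\,\cc\,a_2/\sqrt h\ge ch^{-\tau}\cc$ for some $\pi$ of rank two. So the wide sections contribute at most $Ch^{\tau/2}$ to \eqref{bad}.

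\subsection{Case II: long sections}
For a long section, \eqref{G} with $H=\bar h$ gives $\vt\le Ch^{\gamma/2}$. The line $y+\R\xi$ contains a segment in $\Omega^*$ that starts at $y$ and has length $c|DP(y)\cdot\xi|$. By the last assertion of Lemma \ref{growth},
\[
|DP(y)\cdot\xi|\le CH_*,\qquad H_*:=h^{\gamma/2}.
\]
Let $A$ be the set of points in one patch whose section of height $h$ is long and has $|\xi\cdot e_1|\ge n^{-1/2}$; the other coordinates are treated alike. Let $\pi y=y_1$. For $H\ge H_*$ and $y\in A$, the ellipsoid $E_H(y)$ contains $B_{cH}$ and $ch^{10\tau}\xi$. It therefore contains a tangent vector whose first coordinate is at least $ch^{10\tau}$.

Take a net of $A$ at such a height. As in Case I, at most $Ch^{-30\tau}H^{-d/2}$ of its points have $|\pi Z_i'|\ge h^{30\tau}$. At any other net point, use a frame whose first coordinate $t$ is an affine function of $y_1$. Let $A'$ be the part of $Z_i'$ where the tangential gradient of $t$ is at least $ch^{10\tau}$. Then $A\cap Q$ lies within distance $Ch$ of $A'$. The set $t(A')$ has measure at most $Ch^{20\tau}$, so by the coarea formula $A'$ has area at most $Ch^{10\tau}$. Lemma \ref{thin}(ii) applies. Hence $n_H=H^{d/2}[1]_H(A)$ satisfies $n_{\eta H}\le C_0n_H+C_\eta h^{-30\tau}$, and
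\[
n_{H_*}\le Ch^{-30\tau-\eps}.
\]

For $h\le H\le H_*$ and $y\in A$, either $(y,H)$ is wide, or \eqref{G} gives $\vt\le CH^\gamma h^{-15\tau}\le Ch^{180\tau}$. With Case I, this shows first that $[\cc]_{H_*}(A)\le Ch^{\gamma\tau/4}$. It also shows, by \eqref{rec} applied to the points that are not wide, that
\[
[\cc_\pi]_{\eta H}(A)\le C_0[\cc_\pi]_H(A)+C_\eta h^{\gamma\tau/4}\qquad(h\le H\le H_*).
\]
At height $h$ we have $\cc\approx\cc_\pi$ on $A$. Iterating, summing over the patches and taking $\eps$ small, we obtain \eqref{bad}.

\subsection{Case III: needles}
Here $o(1)$ denotes a quantity that tends to zero uniformly as $h_0\to0$, the other constants being fixed.

In a needle, and in the sections of smaller height centred in it, the second condition of Definition \ref{defflat} holds by Lemma \ref{holder} and the continuity of $f$ and $g$. So the first condition fails in the needle, and $|DP(y)\cdot e|\le Ca_1^2$ for $e\in E$. Hence
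\begin{equation}\label{needle}
|DP(y)\cdot\xi|\le Ca_1,\qquad a_n\le Ca_1^2,\qquad a_2^2\le Ch^{\alpha/2}a_n .
\end{equation}
Use frame coordinates $(t,z)\in\R\times\R^{n-1}$ along $\xi$ and $\xi^\perp$, and normalise $\max_{B_1}|P|=1$. Expand $P$ to first order in $z$ and to order $k=\lceil1/\tau\rceil$ in $t$, obtaining
\[
\tilde P(t,z)=b_0(t)+b(t)\cdot z,\qquad W=(b_0,b).
\]
Before normalisation, the error is $O(a_2^2+a_1^{k+1})$, while $|b(t)|\ge ca_n$ by \eqref{needle}. Thus for fixed $R$,
\begin{equation}\label{poly}
\|P-\tilde P\|_{C^2(B_R)}=o(1)\min_{|t|\le R}|b(t)|,\quad \max_{[-1,1]}|W|\approx1,\quad \kappa=|b(0)|\ge ch .
\end{equation}
In particular, each point of $Z\cap B_1$ is within $o(1)$ of a point of $\{\tilde P=0\}$ with the same $t$, and conversely. We identify such corresponding points.

Consider another needle centred in $Q$, at most a fixed number of levels below. Its long axis differs from $\pm\xi$ by $O(a_2/a_1)$. By \eqref{needle}, using $\xi$ in place of that axis changes its $a_1$ and $\kappa$ by factors $1+o(1)$, and its coordinate $t$ by $o(1)$. For needles we therefore have
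\begin{equation}\label{kappa}
\kappa(y,\eta h)\ge c\eta\,\kappa(y,h),\qquad \kappa(y',h)\approx|b(t)|\quad\text{if }y'=(t,z)\in Q .
\end{equation}

The \emph{slope} of a zero $(t,z)$ of $\tilde P$ with $|t|,|z|\le1$ is $s=|b(t)|/|\partial_t\tilde P(t,z)|\ge c|b(t)|$. Given $L$ and $s_0$, call the zero \emph{simple} if
\[
s\le s_0\qquad\text{and}\qquad |W|\le L|W(t)|\ \text{ on }[t-s,t+s].
\]

\begin{lemma}\label{sweep}
For $\eps>0$ there is $L=L(\eps,n,k)$ such that, for every $s_0$ and every measurable $I\subset[-1,1]$, the non-simple zeros in $I\times B_1$ have a $z$-projection of measure at most $\eps+C|I|/s_0$.
\end{lemma}

\begin{proof}
Let $\Gamma=W/|W|$. Let $r(t)$ be the smaller of $1$ and the distance from $t$ to the complex roots of $W\cdot W$. At a zero, $|W|\le2|b|$ and $\partial_t\tilde P=|W|\,\Gamma'\cdot(1,z)$, so $1/s\le4|\Gamma'|$. Factorising $W\cdot W$ gives $|W(t+t')|\le(1+|t'|/r)^k|W(t)|$. So at a non-simple zero,
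\[
\frac1s\le\frac1{s_0}+\min\Big\{4|\Gamma'|,\frac1{L'r}\Big\},\qquad L'=L^{1/k}-1 .
\]
The hyperplane $\{\tilde P(t,\cdot)=0\}$ moves with normal speed $1/s$. It thus suffices to show that the integral of this minimum over $[-1,1]$ tends to zero as $L\to\infty$, uniformly in $W$.

Fix $\eps_1>0$. For $\mu>0$, consider all $W$ of degree at most $k$ and all intervals in $[-1,1]$ on which $W\ne0$, $r|\Gamma'|\le\mu$ and $\operatorname{osc}\Gamma\ge\eps_1$. On such an interval,
\[
\eps_1\le\mu\int\frac{dt}r\le C\mu\log\frac2{\min r}.
\]
So the supremum of $\min r$ over this family is at most $2e^{-c\eps_1/\mu}$. This supremum is semialgebraic in $\mu$, and a positive semialgebraic function is bounded below by a power near zero. Hence the family is empty for some $\mu>0$.

The set $\{r|\Gamma'|\le\mu\}$ splits into boundedly many intervals on which the components of $\Gamma$ are monotone. It therefore contributes at most $C\eps_1$ to the integral. Its complement contributes at most $(L'\mu)^{-1}\int|\Gamma'|\le C/(L'\mu)$.
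\end{proof}

\begin{lemma}\label{simple}
Given $\eta$ and $L$, there are $s_0,\kappa_1,j_0$ such that the following holds for small $h_0$. Let $y'\in Z\cap Q$ be simple, with slope $s$, in a needle of level $l$.
\begin{enumerate}
\item[(i)] If $\kappa_0\le\kappa_1$ and $j\ge\frac2\gamma\log_\eta s+j_0$, then $y'$ is not an irregular needle at all of the levels $l,\dots,l+j$.
\item[(ii)] If $b''=o(1)$ and $s\ge s_1$ for a fixed $s_1>0$, then $y'$ is flat at some level in $[l,l+N(s_1)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stretch the $t$-axis and let $\hat P(t,z)$ be $P(y'+(\pm st,z))$ divided by the value of $|b|$ at $y'$. With the appropriate sign, \eqref{poly} and simplicity give
\[
\partial_t\hat P(0)=1+o(1),\qquad |D_z\hat P(0)|=1+o(1),\qquad \|\hat P\|_{C^2(B_R)}\le C(L,R).
\]
In these coordinates the sets $M_{h'}(y')$, $h'\le h_l$, lie in $\{|z|\le C\}$. Their half-width $\omega$ in $t$ decreases with $h'$, starting from $\omega\approx1/s$. Such a set contains a vector $\omega(1,\nu)$ with $|\nu|\le C/\omega$. If $\omega\ge\omega_0$ for a large constant $\omega_0$, then $\hat P>0$ at the points $t(1,\nu)+(0,z)$ with $c\le t\le2c$, $|z|\le c$ and $D_z\hat P(0)\cdot z\ge0$, where $c=c(L)$. By \eqref{dens},
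\begin{equation}\label{fin}
\vt\ge c(L)/\omega\qquad\text{as long as }\omega\ge\omega_0 .
\end{equation}

(i) Suppose that $y'$ stays irregular. While \eqref{fin} holds at level $l+i$, \eqref{G} gives $cs^{3/2}\le C\eta^{\gamma i}$. So there is a last such level, with $i\le\frac2\gamma\log_\eta s+C$. There $\omega_0\le\omega\le\omega_0/\eta$. Hence in the frame of that needle $|DP(0)|\ge\mu=\mu(L,\eta)$. Since $\kappa<\kappa_1$, in that frame
\[
P=t\big(\partial_tP(0)+O(|t|+|z|)\big)+O(\kappa_1),\qquad|\partial_tP(0)|\ge\mu/2 .
\]
Given $j_1$, a small $\kappa_1$ therefore ensures $\vt\ge c(\mu)$ for the next $j_1$ levels. By \eqref{decay}, the last of these ellipsoids has diameter $D\le C\eta^{c(\mu)j_1}$. Let $a\ge c\eta^{j_1}$ be its half-width in $t$. In its own frame, $|DP(0)|\ge\mu a/4$, while $|D^2P|\le CaD+o(1)$ because $\tilde P$ is affine in $z$. For large $j_1$ this section is flat, a contradiction.

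(ii) Let $\eps=\eps(L)$ be small. We claim that for small $s_0$, the point $y'$ is flat at the first level with $\omega\le\eps$, and that $\vt\ge cs$ until then. By \eqref{decay}, this proves (ii).

If the claim fails, there is a sequence of counterexamples with $s\to0$ and with $\hat P$ converging in $C^2_{\rm loc}$ to a polynomial
\[
\hat P_\infty=q(t)+(q_0+tq_1)\cdot z,\qquad q(0)=0,\quad q'(0)=1 .
\]
Suppose first that $q$ has even degree and a negative leading coefficient. Then $\{\hat P_\infty\ge0\}$ is bounded in each cylinder $\{|z|\le C\}$. So $|\Omega^*\cap S_8|\le C|E|/\omega$, and the sections are doubling by \eqref{fin}. In every other case $\hat P_\infty>0$ on a half-cylinder $\{\pm t>C,\ |z|<c\}$, and $\vt\ge c$ for large $\omega$.

In both cases there is $\Lambda$ such that, for any fixed $\Lambda'$ and far enough along the sequence, the sections with $\Lambda\le\omega\le\Lambda'$ are $\Lambda$-doubling. This range is traversed, by \eqref{fin} and \eqref{decay}, and by \eqref{nest} the height drops in it by a factor at least $\Lambda'/\Lambda$. By \eqref{decay}, the sections with $\omega\le\Lambda$ lie in $\{|z|\le C(\Lambda/\Lambda')^{c}\}$. Since $\Lambda'$ is arbitrary, they converge to segments of the $t$-axis.

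It follows that $\vt\ge c$ for $\eta\eps\le\omega\le\omega_0$. At the first level with $\omega\le\eps$ we have, in the frame, $|DP(0)|\ge c\omega$ and $|D^2P|\le C(L)\omega^2$. So this section is flat.
\end{proof}

We can now sum the costs along a run of irregular needles.

\begin{lemma}\label{run}
Let $\eta$, and then $\kappa_0$ and $h_0$, be small. Let $A$ be a set of irregular needles of level $l$ with $\kappa\ge\eta^m$, $m\ge1$. Let $A_j\subset A$ consist of the points that are irregular needles at all levels $l,\dots,l+j$. Then
\[
\sum_{j\ge0}[\cc]_{l+j}(A_j)\le C\eta^{-\delta m/2}[\cc]_l(A).
\]
\end{lemma}

\begin{proof}
Fix $L$ from Lemma \ref{sweep}, for an $\eps\le\frac12\eps(\eta)$ that is also small in terms of $n$. Then fix $s_0$ from Lemma \ref{simple}. In the frame of a needle, \eqref{kappa} shows that the irregular points of the core have $t\in I=\{|W|\le C\kappa_0\}\cap[-1,1]$. By Remez's inequality, $|I|\le C\kappa_0^{1/k}$. For small $\kappa_0$, Lemma \ref{thin}(i) therefore gives
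\begin{equation}\label{step}
[\cc]_{i+1}(A_j)\le C_0[\cc]_i(A_j)\qquad(l\le i<l+j),
\end{equation}
with $C_0$ depending only on $n$ and $k$.

Now let $j\ge10m/\gamma+C$ and $i=\lfloor\gamma j/10\rfloor$. By \eqref{kappa}, up to level $l+i$ the points of $A_j$ have slope at least $\eta^{m+2i+1}$. Since $i+\frac2\gamma(m+2i+1)+j_0\le j$, Lemma \ref{simple}(i) shows that they are not simple in any needle of these levels. Lemmas \ref{sweep} and \ref{thin}(ii) then apply at each of these levels. So for the core $Q$ of a point $y\in A_j$ at level $l$,
\[
[1]_{l+i}(A_j\cap Q)\le CC_0^i\eta^{-id/2}.
\]
By \eqref{G}, each of the sections counted here has cost at most $Ch_{l+i}^{d/2}\eta^{\gamma i/2}a_1(y,h_l)$. In the frame of $(y,h_l)$, the set $\Omega^*\cap Q$ contains a ball of radius $c\kappa$, so $\vt(y,h_l)\ge c\eta^{nm}$. Using \eqref{step} for the remaining levels, we obtain for every $j$
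\[
[\cc]_{l+j}(A_j)\le CC_0^j\min\big\{1,\eta^{\gamma^2j/20-nm}\big\}[\cc]_l(A).
\]
Since $C_0$ does not depend on $\eta$, for small $\eta$ the sum of these factors is at most $CC_0^{40nm/\gamma^2}\le C\eta^{-\delta m/2}$.
\end{proof}

It remains to count the runs. The next lemma provides the hypothesis of Lemma \ref{simple}(ii).

\begin{lemma}\label{twist}
The set of regular needles of height $h$ has $[\mm]_h\le C$. Outside a subset with $[\mm]_h\le Ch^{c}$, they satisfy $b''=o(1)$.
\end{lemma}

\begin{proof}
Let $B$ be the restriction of $D^2v_h$ to the tangent spaces of $Z$, and let $\sigma_d(B)$ be the $d$-th elementary symmetric function of its eigenvalues. In a chart $\varphi$, the function $v_h\circ\varphi+C|z|^2$ is convex with bounded gradient. Hence
\begin{equation}\label{det}
\int_Z\det(\mathrm{Id}+B)\,d\HH^{n-1}\le C .
\end{equation}
For a regular needle, let $Y=Z\cap(y+c\kappa_0\rho^2E)$. At each point of $Y$, the ellipsoid $E$ contains a tangent vector of length $c\kappa_0a_1$. So the least eigenvalue of $B$ is at most $Ch/(\kappa_0a_1)^2$. Computing the area of $Y$ in the frame gives $\int_Y\sqrt{\det B}\ge c(\kappa_0)h^{(n-1)/2}$. Therefore
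\begin{equation}\label{local}
\mm\le C(\kappa_0)\int_Y\sqrt{\sigma_d(B)}\,d\HH^{n-1}.
\end{equation}
Separated points have disjoint sets $Y$, so \eqref{det} gives the first assertion. For the second, by \eqref{local} and the Cauchy--Schwarz inequality, it suffices to find $X\subset Z$ of measure at most $Ch^{c}$ such that $b''=o(1)$ whenever $Y\not\subset X$.

Locally we may take $P=y_n-\psi(y_1,\dots,y_{n-1})$, since changing the defining function changes the normalised $P$ by $o(1)$. On cubes of side $h^\tau$, replace $\psi$ by a Taylor polynomial of fixed degree, with $C^3$ error $h^2$. Write $\mathsf A=D^2\psi$. For dyadic $\mu\in[h^2,1]$, consider the polynomials $F_\mu=\det(\mathsf A^2+\mu^2)$. Let $X$ consist of the points where some $F_\mu$ is less than $h^{\tau/2}$ times its maximum on the cube, together with the points where $\operatorname{tr}B>h^{-2\tau}$. By Remez's inequality and \eqref{det}, $X$ has measure at most $Ch^c$.

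Let $y'\in Y\setminus X$. On the ball of radius $r=h^{2\tau}$ about its projection, each $F_\mu$ varies by at most a factor $2$. The matrix $(\mathsf A+i\mu)^{-1}$ is a polynomial divided by $F_\mu$, and its norm is at most $1/\mu$. By Markov's inequality, its derivatives are at most $C/(r\mu)$. So for any vector $e$,
\[
|D^3\psi(e,e,\cdot)|\le\frac{C}{r\mu}\,|(\mathsf A+i\mu)e|^2 .
\]
Let $e$ be the horizontal part of $\xi$, and choose $\mu\approx|\mathsf Ae|+h^2$. This gives $|\partial_e(\mathsf Ae)|\le Cr^{-1}(|\mathsf Ae|+h^2)$. Since $a_1\ll r$, Gronwall's inequality shows that, before normalisation,
\[
|b''|\le Ca_2a_1^2r^{-1}\big(|\mathsf A(y')e|+h^2\big)+o(a_n).
\]
On the other hand, $E\cap T_{y'}Z$ contains a ball of radius $ch^{1/2+\tau}$. Evaluating $D^2P(y')$ on this ball and on $a_1\xi$ gives $\max_{y+E}|P|\ge c\,a_1h^{1/2+\tau}|\mathsf A(y')e|+ca_n$. After normalisation, $|b''|\le Ch^{6\tau}+o(1)$.
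\end{proof}

\begin{lemma}\label{exit}
For small $\kappa_0$ there are $J$ and $N$ such that the following holds for small $h_0$. Suppose that $y$ is a regular needle with $b''=o(1)$ at level $l$, and an irregular needle at the levels $l+1,\dots,l+J$. Then $y+\sqrt\rho\,E_{h_l}(y)$ meets $\mathcal W_{l'}^N$ for some $l'\in[l,l+N]$.
\end{lemma}

\begin{proof}
In the frame of level $l$, we have $|b(t)|\ge\kappa_0/2$ on a slab $|t|\le2c_1\kappa_0$. With $\eps,L,s_0$ as in Lemma \ref{run}, put
\[
r_*=\eps s_0,\qquad r_j=\min\Big\{r_*,\ c_1\kappa_0\frac{a_1(y,h_l)}{a_1(y,h_{l+j})}\Big\}\qquad(0\le j\le J).
\]
The cylinder $U_j=[-r_j,r_j]\times B_{\rho/2}$ in the frame of level $l+j$ lies in that slab. The property $b''=o(1)$ passes to these frames, because up to $o(1)$ their coordinates $t$ are proportional.

Suppose that no $U_j$ contains a simple point. By Lemma \ref{sweep}, for $|t|\le r_j$ the half-space $\{\tilde P(t,\cdot)>0\}$ differs in $B_{\rho/2}$ from the one at $t=0$ by a set of measure at most $C\eps$. The boundary of the latter passes through the origin. As $\eps$ is small, $\Gamma=W/|W|$ satisfies $|\Gamma(t)-\Gamma(0)|\le\rho/10$ for $|t|\le r_j$. Hence $\vt\ge cr_j\ge c\kappa_0$ at all these levels. By \eqref{decay}, $r_J=r_*$ if $J$ is large.

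At level $l+J$, on $[-r_*,r_*]$ we have $|W|\le2W\cdot\Gamma(0)=2b\cdot b(0)/|b(0)|$. The right side is positive, is affine up to $o(1)$, and equals $2\kappa$ at the origin. So $|W|\le5\kappa_0$ on this interval. Since $W$ has degree at most $k$, \eqref{poly} gives $\kappa_0\ge cr_*^k$. This is false for small $\kappa_0$.

Thus some $U_j$ contains a simple point $y'$. It lies in the slab, so its slope is at least $c\kappa_0\eta^J$. By Lemma \ref{simple}(ii), $y'$ is flat at a level $l'$ with $l'-l$ bounded. Also $E_{h_l}(y')$ contains a tangent vector of length $c\kappa_0a_1$, which gives the second condition in the definition of $\mathcal W_{l'}^N$. Finally, suppose that $y'$ were flat at a level far above $l$. By Lemma \ref{flat}(i), the core of that section would contain $y$, and $y$ would be flat at level $l$. It is not, so $y'\in\mathcal W_{l'}^N$ for large $N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
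The bound for $\mathcal R_l$ follows from Lemma \ref{twist}, since $\cc\le C\mm$ and $J$ is fixed.

Let $\mathcal E_i$ be the set of points that are regular needles at level $i$ and irregular needles at the next $J$ levels. By Lemmas \ref{twist}, \ref{exit} and \ref{pack},
\begin{equation}\label{exits}
\sum_i[\cc]_i(\mathcal E_i)\le C\sum_ih_i^{c}+C\sum_{l}[\mm]_{l}(\mathcal W_{l}^N)<\infty .
\end{equation}
Let $y\in\mathcal N_l\setminus\mathcal R_l$ with $l\ge1$. The points that are wide or long at level $l$ give a finite sum by \eqref{bad}. Any other $y$ is an irregular needle at the levels $i+1,\dots,l$ for some $i<l$ such that one of the following holds.
\begin{itemize}
\item $y\in\mathcal E_i$. Then $\kappa\ge c\eta\kappa_0$ at level $i+1$. By Lemma \ref{run}, the sum over $l$ is at most $C[\cc]_i(\mathcal E_i)$.
\item $y$ is wide or long at level $i$, or $i=0$. Then $\kappa\ge ch_{i+1}$ at level $i+1$. By Lemma \ref{run} and \eqref{bad}, the sum over $l$ is at most $Ch_i^{\delta/2}$.
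\end{itemize}
Both bounds are summable in $i$, the first by \eqref{exits}.
\end{proof}

\section{The $\HH^{n-1}$ estimate}\label{S6}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal F_l$ be the set of points of $Z_K$ that are flat for the first time at level $l$, and let $\mathcal N_\infty=\bigcap_l\mathcal N_l$. Then
\[
\Sigma\cap K\subset\partial v(\mathcal N_\infty)\cup\bigcup_l\big(\Omega\cap\partial v(\mathcal F_l)\big).
\]

For $l\ge1$ we have $\mathcal F_l\subset\mathcal N_{l-1}$. A regular needle contains a tangent vector of length $c\kappa_0a_1$, so $\mathcal F_l\cap\mathcal R_{l-1}\subset\mathcal W_l^N$ for large $N$. Cover each $\mathcal F_l$ by the cores of a net. Lemma \ref{flat}(iii) gives
\[
\sum_l\HH^{n-1}\big(\Omega\cap\partial v(\mathcal F_l)\big)\le C+C\sum_l[\mm]_l(\mathcal W_l^N)+C\sum_l[\cc]_l(\mathcal N_l\setminus\mathcal R_l).
\]
The right side is finite by Lemma \ref{pack} and Proposition \ref{key}.

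Next, cover $\mathcal N_\infty$ by the cores of a net at level $l$. By \eqref{nest}, each $\partial v(Q)$ lies in an ellipsoid with semiaxes $Ch_l/a_i$. It is covered by $C\prod_i(a_1/a_i)$ balls of radius $h_l/a_1$, and this radius is at most $C\sqrt{h_l}$ by \eqref{dens}. The $(n-1)$-th powers of these radii sum to at most $C\cc$. Letting $l\to\infty$ and using Proposition \ref{key}, we obtain
\[
\HH^{n-1}\big(\partial v(\mathcal N_\infty)\big)\le C\sup_l\,[\cc]_l(\mathcal N_l)<\infty .
\]
Hence $\HH^{n-1}(\Sigma\cap K)<\infty$. For convex $\Omega$ and $f\in C(\overline\Omega)$, the choice $K=\overline\Omega$ gives the last assertion.
\end{proof}

\end{document}
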